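\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}

\begin{document}
\begin{frontmatter}
\title{Stochastic heat and Burgers PDEs and a Harnack inequality without positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that multiplicative noise imposes a pathwise Harnack inequality on every adapted local solution of the heat equation, whatever its sign. No boundary or integrability condition is required, and the tail of the random constant is bounded independently of the solution. The result covers space-time white noise with measurable random coefficients, nondegenerate coloured noise in every dimension, and a single Brownian motion with an explicit smooth coefficient. Consequently the noise removes Tychonoff's counterexample: the Cauchy problem has at most one solution, with no growth condition. Through the Cole-Hopf transformation we also show that adapted controls acting outside an interval steer the stochastic Burgers equation onto a different trajectory with probability zero.
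\end{abstract}
\end{frontmatter}

\section{Introduction}

The substitution $U=-\partial_x\ln V$ of Cole \cite{Cole} and Hopf \cite{Hopf} links the Burgers and heat equations
\[
U_t+2UU_x=U_{xx},\qquad V_t=V_{xx}.
\]
It involves only \emph{positive} solutions of the heat equation, and these are very rigid. They are determined by their initial values \cite{Widder}, and Harnack's inequality \cite{Moser} gives
\begin{equation}\label{eq:intro}
\sup_{Q^-}|V|\le C\sup_{Q^+}|V|
\end{equation}
for a compact space-time set $Q^-$ and any later open set $Q^+$, with $C$ independent of $V$.

Solutions of variable sign have none of this rigidity. The functions $e^{-k^2t}\cos kx$ violate (\ref{eq:intro}). Tychonoff \cite{Tych} found a nonzero solution with zero initial value. A force acting on a small set can bring any solution to rest in finite time \cite{LR,FI}. The last fact is the reason why a localized force can steer the Burgers equation onto any nearby trajectory \cite{FI}.

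Under a random force the two equations become
\begin{align}
dU&=(U_{xx}-2UU_x)\,dt-\partial_x\xi(dt,x),\label{eq:burgers}\\
dV&=V_{xx}\,dt+V\,\xi(dt,x),\label{eq:she}
\end{align}
where $\xi$ is white in time; see Bertini and Giacomin \cite{BG}. Englezos, Frangos, Kartala and Yannacopoulos \cite{EFKY} extended the transformation to random coefficients and to backward equations. They were motivated by the question of whether adapted controls can drive a stochastic Burgers system to a desired state. Their controls act on the whole line, and one of them is the diffusion coefficient itself.

For controls confined to part of the space, the linear problem has been studied since the work of Barbu, R\u{a}\c{s}canu and Tessitore \cite{BRT}. Tang and Zhang \cite{TZ} proved null controllability with an extra control acting everywhere in the diffusion. L\"u \cite{Lu} removed that control for spatially constant noise, and \cite{HLP} treats a Burgers equation with such noise. Recently L\"u and Wang \cite{LW} obtained null controllability on the torus for analytic noise coefficients. Huang and Liu \cite{HL} showed that it can fail for a smooth coefficient in one dimension, disproving a conjecture of L\"u and Zhang \cite{LZ}.

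The purpose of this paper is to establish a much stronger rigidity principle. \emph{If the noise is sufficiently rich in space, then (\ref{eq:intro}) holds almost surely for every adapted solution, of any sign.} The constant is random, but all moments of its logarithm are bounded independently of the solution (Theorem \ref{thm:harnack}). The noise may be arbitrarily weak, and one Brownian motion is enough in every dimension. There are three consequences, each false without noise.
\begin{itemize}
\item The Cauchy problem on $\R^d$ has at most one continuous adapted solution (Theorem \ref{thm:unique}). This includes nonlinear equations driven by space-time white noise. The standard uniqueness theorems, such as \cite{Shiga,CD}, restrict the growth or the moments of the solution.
\item The size of a local solution on any small ball at time $T$ bounds its past in the interior of the whole domain (Theorem \ref{thm:back}). The usual failure of null controllability says that square integrable controls cannot reach zero with probability one. Here no adapted control reaches zero with positive probability, even on a small ball.
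\item Two distinct local solutions of (\ref{eq:burgers}), driven by the same space-time white noise, almost surely agree on no interval at the final time, whatever adapted controls act from outside (Theorem \ref{thm:burgers}). A similar result holds for smooth noises of finite range.
\end{itemize}
Harnack inequalities for \emph{nonnegative} solutions of stochastic PDEs were proved by Dareiotis and Gerencs\'er \cite{DG} and Wang \cite{Wang}. In those works a deterministic property survives the noise. Here the noise creates it, as in the regularization by noise of Flandoli, Gubinelli and Priola \cite{FGP}.

The mechanism is the following. A solution of the heat equation can decay faster than a positive one only through cancellation. Multiplicative noise spoils the cancellation, and an adapted solution cannot prepare for this in advance. We quantify the effect over one short time step, with a failure probability small enough for a union bound. A barrier argument then gives (\ref{eq:intro}).

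Section \ref{sec:model} presents the model and three preliminary estimates. Section \ref{sec:bump} shows how the noise resolves small spatial scales, and Section \ref{sec:step} proves the one-step bound. The Harnack inequality is established in Section \ref{sec:harnack}. Section \ref{sec:app} contains the applications.

\section{The Random Heat Equation and Mathematical Preliminaries}\label{sec:model}

\subsection{The model}

We work on a filtered probability space $(\Omega,\cF,P;\mathbb F)$ satisfying the usual conditions. After enlarging it if necessary, time runs over $\R$. Let $G_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$ and $P_t\varphi=G_t*\varphi$.

A \emph{noise} $\xi$ is a Gaussian martingale measure in the sense of \cite{Walsh,Dalang}. For each test function $\varphi$, the expression $\int\varphi(x)\,\xi(dt,dx)$ is the differential of an $\mathbb F$-Brownian motion with variance rate $\cQ(\varphi)$. We always require that
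\begin{equation}\label{eq:dalang}
\cQ(\varphi)\le\int|\varphi|\,(|\varphi|*\mu)\,dx,\qquad
\sup_x\,(G_t*\mu)(x)\le\kappa\, t^{\alpha-1}\quad(0<t\le1)
\end{equation}
for a positive measure $\mu$ and constants $\kappa\ge1$, $\alpha\in(0,1]$. Space-time white noise on the line has $\cQ(\varphi)=\int\varphi^2$, $\mu=\delta_0$ and $\alpha=1/2$. For a bounded covariance, $\mu$ is a multiple of Lebesgue measure and $\alpha=1$.

Our equation is
\begin{equation}\label{eq:main}
dV=(\Delta V+cV)\,dt+\beta V\,\xi(dt,x).
\end{equation}
Let $I$ be an interval and $D\subset\R^d$ be open. A \emph{solution on $I\times D$} is a real, adapted, jointly continuous random field that satisfies (\ref{eq:main}) in the It\^o sense against every test function in $C_c^\infty(D)$. Nothing is assumed about its sign, its moments, or its behaviour at the boundary.

To describe the example with one Brownian motion, form a sequence $\vartheta_1,\vartheta_2,\dots$ by writing consecutive blocks $w=1,2,\dots$. Block $w$ lists the $2dw$ functions
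\[
\cos(2^lx_i),\quad\cos(2^lx_i-\pi/4),\qquad 0\le l<w,\quad1\le i\le d.
\]
For a real trigonometric polynomial $b_0$ and any $\varepsilon\ne0$, put
\begin{equation}\label{eq:b}
b_*(x)=b_0(x)+\varepsilon\sum_{j\ge1}2^{-j^3}\vartheta_j(x)\cos\big(2^{j^2}x_1\big).
\end{equation}
Such functions are smooth, and they are dense among smooth periodic functions.

\begin{assumption}\label{as}
Either
\begin{itemize}
\item[(W)] $d=1$, $\xi$ is space-time white noise, and $c,\beta$ are predictable random fields with $|c|\le\kappa$ and $\kappa^{-1}\le|\beta|\le\kappa$;
\end{itemize}
or $c=0$, $\beta=1$ and one of the following holds:
\begin{itemize}
\item[(N)] $\cQ(\varphi)\ge\kappa^{-1}\int|\hat\varphi(k)|^2\exp(-|k|^{1/20})\,dk$ for all $\varphi$;
\item[(S)] $\xi(dt,x)=b_*(x)\,dW(t)$ for a single real Brownian motion $W$;
\item[(P)] $d=2$ and $\xi(dt,x)=\xi_1(dt,x_1)+\xi_2(dt,x_2)$, where $\xi_1,\xi_2$ are independent noises on the line satisfying (N).
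\end{itemize}
\end{assumption}

This assumption is in force from now on. Case (P) will serve for the Burgers equation. Unless stated otherwise, constants $C$ and $C_m$, and the meaning of ``large'', depend only on the \emph{data} $d,\kappa,\alpha,b_*$ and on the index $m$.

\subsection{Notation and preliminary estimates}

We write $\|\cdot\|_m$ for the norm of $L^m(\Omega)$, $|\cdot|_2$ for Lebesgue $L^2$ norms, and $\delta\big((t,x),(t',x')\big)=|t-t'|^{1/2}+|x-x'|$. Given a starting time $t_0$, let
\[
\cI u(t,x)=\int_{t_0}^t\!\int G_{t-r}(x-z)\,u(r,z)\,\big[c(r,z)\,dz\,dr+\beta(r,z)\,\xi(dr,dz)\big].
\]
If $V$ is a solution and $\chi\in C_c^\infty(D)$, the usual passage from the weak to the mild form gives
\begin{equation}\label{eq:mild}
\chi V(t)=P_{t-t_0}(\chi V(t_0))+\int_{t_0}^tP_{t-r}\big(V\Delta\chi-2\nabla\!\cdot\!(V\nabla\chi)\big)(r)\,dr+\cI(\chi V)(t).
\end{equation}

\begin{proposition}\label{pr:mom}
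For $m\ge2$ there is $\tau_m>0$ with the following property. Let $H$ be a finite sum of positive multiples of functions $e^{\lambda\cdot x+|\lambda|^2t}$, and let $t_1-t_0\le\tau_m$. If $u$ is predictable and $\|u\|_m\le H$ on $[t_0,t_1]\times\R^d$, then $\|\cI u\|_m\le H/2$ there. Hence $v=\sum_{j\ge0}\cI^ju$ solves $v=u+\cI v$ and satisfies $\|v\|_m\le2H$.
\end{proposition}

\begin{proof}
Splitting $u$ in proportion to the terms of $H$, we may assume that there is only one term. Then
\[
G_r(x-z)H(t-r,z)=H(t,x)\,G_r(x+2r\lambda-z).
\]
So the drift part of $\cI u$ has norm at most $\kappa(t-t_0)H$. By (\ref{eq:dalang}) and the Burkholder, Minkowski and Cauchy-Schwarz inequalities, the squared norm of the stochastic part is at most $C_mH^2\int_0^{t-t_0}r^{\alpha-1}dr$.
\end{proof}

Suppose next that $\|u\|_m\le1$ on a time interval of length at most one. Consider the martingales
\[
N^{t,x}(\cdot)=\int_{t_0}^{\cdot\wedge t}\!\int G_{t-r}(x-z)\,(\beta u)(r,z)\,\xi(dr,dz).
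\]
Take two points with $t\le t'$ at distance $\delta\le1$. For $r<t$ their kernels differ in $L^1$ by at most $C(\delta/\sqrt{t-r})^\alpha$. The same inequalities therefore give
\begin{equation}\label{eq:incr}
\big\|\sup|N^{t,x}-N^{t',x'}|\,\big\|_m\le C_m\,\delta^{\alpha/2}.
\end{equation}

Let $g$ be an $\cF_{t_0}$-measurable continuous function supported in a given ball $B$. The \emph{free solution} from $g$ is the solution of $V^*=P_{t-t_0}g+\cI V^*$ on $[t_0,\infty)\times\R^d$, with $c$ replaced by $c1_B$. It is constructed by dividing by $\sup|g|$ and iterating Proposition \ref{pr:mom}. By (\ref{eq:incr}) and Kolmogorov's criterion it is continuous. Moreover, its supremum over a compact set, divided by $\sup|g|$, has moments bounded independently of $g$.

\begin{proposition}\label{pr:holder}
Let $\rho\le1/2$, and let the domain of a solution $V$ contain $\mathcal C=[t_0-2\rho^2,t_0+\rho^2]\times\bar B(x_0,2\rho)$. There is a random variable $\Xi$, with $\|\Xi\|_m\le C_m$ for all $m$, such that
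\[
|V(z)-V(z')|\le\Xi\,\big(\delta(z,z')/\rho\big)^{\alpha/4}\sup_{\mathcal C}|V|
\]
for all $z,z'\in[t_0-\rho^2,t_0+\rho^2]\times B(x_0,\rho)$.
\end{proposition}

\begin{proof}
Use (\ref{eq:mild}) from time $t_0-2\rho^2$, with a standard cutoff for $B(x_0,2\rho)$ equal to one on $B(x_0,3\rho/2)$. The Lebesgue integrals obey the bound with a deterministic constant.

Let $\bar v(t)$ be the supremum of $|V|$ over the part of $\mathcal C$ up to time $t$. Define $N^z$ as above with $u=\chi V/\bar v$, where $0/0=0$. The stochastic term at $z$ equals $\int\bar v\,dN^z$. Since $\bar v$ is continuous and nondecreasing, integration by parts gives
\[
\Big|\int\bar v\,d(N^z-N^{z'})\Big|\le2\sup_{\mathcal C}|V|\cdot\sup|N^z-N^{z'}|.
\]
Now apply (\ref{eq:incr}) and Kolmogorov's criterion to the path-valued field $z\mapsto N^z$.
\end{proof}

\begin{proposition}\label{pr:loc}
Let the domain of a solution $V$ contain $\mathcal C=[t_0,t_0+\sigma]\times\bar B(x_0,R)$, where $\sigma\le\min(\tau_2,R^2)$. Suppose that $|V(t_0,\cdot)|\le L$ on this ball for a constant $L$. Let $\chi$ be a standard cutoff for $B(x_0,R)$ equal to one on $B(x_0,R/2)$, and let $V^*$ be the free solution from $\chi V(t_0)$. Then, for $|y-x_0|\le R/(8\sqrt d)$,
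\[
\big\|1_{\{\sup_{\mathcal C}|V|\le L\}}\,(V-V^*)(t_0+\sigma,y)\big\|_2\le CL\exp\Big(-\frac{R^2}{256\,d\,\sigma}\Big).
\]
\end{proposition}

\begin{proof}
Take $(t_0,x_0)=(0,0)$, and let $\tau$ be the first time that $|V|$ exceeds $L$ on the ball. Let $u$ be the middle term of (\ref{eq:mild}) with $V(r)$ replaced by $V(r)1_{r\le\tau}$. Then
\[
|u(t,x)|\le CL\exp\big(-\operatorname{dist}(x,\operatorname{supp}\nabla\chi)^2/8\sigma\big).
\]
Treating $|x|\le R/4$ and $|x|>R/4$ separately, we get $|u|\le H$, where
\[
H=CL\Big(e^{-R^2/128\sigma}+\sum_{i,\pm}e^{\lambda(\pm x_i-R/(4\sqrt d))+\lambda^2t}\Big),\qquad\lambda=\frac R{16\sqrt d\,\sigma}.
\]
Put $v=\sum_j\cI^ju$. The field $v'=(\chi V-V^*-v)1_{t\le\tau}$ is bounded in $L^2(\Omega)$ and satisfies $v'=1_{t\le\tau}\cI v'$. It therefore vanishes, by Proposition \ref{pr:mom}. The required norm is thus at most $2H(\sigma,y)$.
\end{proof}

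\section{Resolution of Small Scales by the Noise}\label{sec:bump}

This section is deterministic and concerns cases (N), (S) and (P). Its result will tell us that if a solution is small when tested against $f$, then it is also small when tested against a narrow piece of $f$.

For a bounded real function $b$ on $\R^d$, let $\|b\|_\cH\in[0,\infty]$ be the least constant such that $|\int b\varphi|^2\le\|b\|_\cH^2\,\cQ(\varphi)$ for all $\varphi$. Fix $\nu\ge0$, which will later be chosen in terms of the data. On $L^2(\R^{1+d};\mathbb C)$ define
\[
S_rf(t,\cdot)=e^{-\nu r}P_rf(t+r,\cdot),\qquad r\ge0.
\]
In the Fourier variables $(\tau,k)$ this is multiplication by $e^{-r\zeta}$, where $\zeta=\nu+|k|^2-i\tau$. Call a Hilbertian seminorm $[\,\cdot\,]$ \emph{admissible} if, for all $f$, $r$ and $b$ with $\|b\|_\cH<\infty$,
\begin{equation}\label{eq:adm}
[f]\le|f|_2,\qquad[S_rf]\le[f],\qquad\int_0^\infty[bS_rf]^2dr\le\|b\|_\cH^2\,[f]^2.
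\end{equation}

Fix a Schwartz function $\phi_1\ge0$ on $\R$ with integral one and spectrum in $[-1,1]$. The \emph{bump} at $x_0$ with frequency $\Lambda$ is
\[
\phi(x)=\prod_{i=1}^d\Lambda\,\phi_1\big(\Lambda(x-x_0)_i\big).
\]
In case (S) we replace it by its periodization over $\pi\mathbb Z^d$. In all cases $\phi+|\nabla\phi|\le C\Lambda^{d+1}$. The integrals of $\phi$ over $B(x_0,\Lambda^{-3/4})$ and over $B(x_0,1)$ both tend to one as $\Lambda\to\infty$. Finally, put $\Sigma(\Lambda)=\{|\tau|\le\Lambda^2,\ |k|\le\Lambda\}$.

\begin{proposition}\label{pr:bump}
Assume (N), (S) or (P). For large $\Lambda$, every $x_0$, every admissible seminorm and every $f$ with spectrum in $\Sigma(\Lambda)$,
\begin{equation}\label{eq:bump}
[\phi f]\le\exp(C\Lambda^{1/20})\,\big([f]+e^{-\Lambda}|f|_2\big).
\end{equation}
\end{proposition}

In case (S) we generate all frequencies by letting the noise interact repeatedly with the drift. This idea comes from hypoellipticity; see \cite{HM} for its use in stochastic PDEs.

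\begin{proof}
\emph{Step 1: filters.} Let $F$ be a rational function that vanishes at infinity and has no poles in $\operatorname{Re}\zeta\ge0$. Write $F(\zeta)=\int_0^\infty e^{-r\zeta}\check F(r)\,dr$. We denote also by $F$ the operator $\int_0^\infty\check F(r)S_r\,dr$, whose symbol is $F(\zeta)$. Then
\begin{equation}\label{eq:calc}
[Ff]\le\sup_{\operatorname{Re}\zeta\ge0}|F(\zeta)|\,[f],\qquad[bFf]\le\|b\|_\cH\,|\check F|_2\,[f].
\end{equation}
The first bound is von Neumann's inequality for a contraction semigroup on a Hilbert space \cite{NF}. The second follows from (\ref{eq:adm}) by Cauchy-Schwarz.

For $a>0$ and an integer $N\ge1$, put
\[
h_1=\Big(\frac\zeta{2a+\zeta}\Big)^N,\quad h_2=\Big(\frac{4N^2a}{4N^2a+\zeta}\Big)^N,\quad F_a=\frac{(1-h_1)h_2}{1-(1-h_1)(1-h_2)}.
\]
On the half-plane, $|1-h_1|\le2Na/|\zeta|$ and $|1-h_2|\le|\zeta|/(4Na)$. So the denominator has modulus at least $1/2$, which gives $|F_a|\le4|h_2|$ and $|1-F_a|\le2|h_1|$. Hence $|F_a|\le4$, Plancherel's identity gives $|\check F_a|_2\le CN\sqrt a$, and
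\begin{equation}\label{eq:filter}
|1-F_a|\le2^{2-N}\ \text{ if }|\zeta|\le a,\qquad|F_a|\le2^{2-N}\ \text{ if }|\zeta|\ge8N^2a.
\end{equation}

\emph{Step 2: cases (N) and (P).} Take $a=9\Lambda^2$ and $N=\lceil2\Lambda\rceil$. If $f$ has spectrum in $\Sigma(2\Lambda)$, then writing $f=F_af+(1-F_a)f$ gives
\[
[bf]\le C\Lambda^2\|b\|_\cH\,[f]+4e^{-\Lambda}\sup|b|\,|f|_2.
\]
Under (N) we have $\|\phi\|_\cH\le\exp(C\Lambda^{1/20})$, and (\ref{eq:bump}) follows. Under (P) the same bound holds for each of the two factors of $\phi$, and we apply the inequality twice.

\emph{Step 3: case (S).} Here $\|b_*\|_\cH\le1$. Fix a large $j$, put $K=2^{j^2}$, and let $f$ have spectrum in $\Sigma(2^j)$. Write $b_*=b^-+b^j+b^+$, where $b^j$ is the $j$th term of the series in (\ref{eq:b}), including the factor $\varepsilon$, and $b^+$ is the sum of the later terms. Each $\vartheta_i$ has frequency at most $2^i$. So on the spectra of the indicated functions we have
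\[
\begin{array}{ll}
|\zeta|\le8^{-j}K^2&\text{for }f\text{ and }b^-f,\\
K^2/4\le|\zeta|\le5K^2&\text{for }b^jf,\\
|\zeta|\ge16^jK^2&\text{for }b^+f.
\end{array}
\]
Moreover, $b_*b^jf=\frac12\varepsilon^22^{-2j^3}\vartheta_j^2f+f'$. The first term has spectrum in $\{|\zeta|\le8^{-j}K^2\}$, and $f'$ has spectrum in $\{|k|\ge K/2\}$.

Take $N=2^j$, $F_-=F_{8^{-j}K^2}$ and $F_+=F_{5K^2}$, and set
\[
\mathcal Tf=F_-\,b_*\,(F_+-F_-)\,b_*\,F_-f.
\]
By (\ref{eq:calc}), $[\mathcal Tf]\le CN^2K^2[f]$. Three applications of (\ref{eq:filter}) give
\[
\big|\mathcal Tf-\tfrac12\varepsilon^22^{-2j^3}\vartheta_j^2f\big|_2\le C2^{-N}|f|_2.
\]
For large $j$ we conclude that
\begin{equation}\label{eq:digit}
[(2\vartheta_j^2-1)f]\le2^{3j^3}\big([f]+2^{-2^j}|f|_2\big).
\end{equation}

Now let $j$ run through block $w=\lceil\log_2\Lambda\rceil$, so that $dw(w-1)<j\le dw(w+1)$ and $2^j\ge\Lambda^2$. Then $2\vartheta_j^2-1$ runs through $\cos(2^{l+1}x_i)$ and $\sin(2^{l+1}x_i)$, $l<w$. Thus (\ref{eq:digit}) holds for the corresponding complex exponentials, with constant $\exp(Cw^6)$.

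By binary expansion, every $e^{ik\cdot x}$ with $k\in(2\mathbb Z)^d\cap[-\Lambda,\Lambda]^d$ is a product of at most $dw$ of these exponentials. If $f$ has spectrum in $\Sigma(\Lambda)$, all intermediate products have spectrum in $\Sigma((d+1)\Lambda)$. Iteration yields
\[
[e^{ik\cdot x}f]\le\exp(Cw^7)\big([f]+2^{-\Lambda^2}|f|_2\big).
\]
The periodized bump is a combination of these $e^{ik\cdot x}$ with coefficients bounded by one. This proves (\ref{eq:bump}).
\end{proof}

\section{A Lower Bound over One Short Time Step}\label{sec:step}

For a large integer $s$ we use the scales
\begin{equation}\label{eq:scales}
\sigma=s^{-7/4},\qquad n=\sigma s^2=s^{1/4},\qquad R=s^{-2/3},\qquad\Lambda=s^2.
\end{equation}
The positive solution $e^{p\cdot x+|p|^2t}$ of the heat equation takes the value $e^{-\sigma|p|^2}$ at $(\sigma,-2\sigma p)$. We show that a noisy solution is very unlikely to be much smaller there, even if it changes sign.

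\begin{proposition}\label{pr:step}
Let $s$ be large and $|p|\le s$. Let $g$ be an $\cF_{t_0}$-measurable continuous function supported in $B(x_0,R)$, with
\begin{equation}\label{eq:g}
|g(x)|\le3e^{p\cdot(x-x_0)}\ \text{ everywhere},\qquad g\ge\tfrac12\ \text{ on }B(x_0,s^{-3/2}).
\end{equation}
Then the free solution from $g$ satisfies
\[
P\Big(|V^*(t_0+\sigma,x_0-2\sigma p)|\le e^{-\sigma|p|^2-n/4}\Big)\le\exp(-s^{1/9}).
\]
\end{proposition}

The proof occupies the rest of the section. All estimates are uniform in $(t_0,x_0)$, which we write as $(0,0)$.

In case (W), Girsanov's theorem removes the potential $c1_{B(0,R)}$ under a measure $\tilde P$ satisfying $P(\cdot)\le C\tilde P(\cdot)^{1/2}$. The bound obtained below in that case is $e^{-n/C}$, which can absorb this loss. So we assume $c=0$ throughout.

Put $y=-2\sigma p$ and, for $t<\sigma$,
\[
\Gamma_t(x)=\frac{G_{\sigma-t}(x-y)}{G_\sigma(y)},\qquad Y_t=\Gamma_t\,V^*(t),\qquad M_t=\int Y_t\,dx.
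\]
Then $M$ is a martingale with final value $M_\sigma=V^*(\sigma,y)/G_\sigma(y)$. The variable
\[
X=e^{\sigma|p|^2}V^*(\sigma,y)=(4\pi\sigma)^{-d/2}M_\sigma
\]
satisfies $|X|\ge|M_\sigma|$. We must bound $P(|X|\le e^{-n/4})$.

For $t<t'<\sigma$, let $\Pi_{t,t'}(x,z)=G_{t'-t}(z-x)\Gamma_{t'}(z)/\Gamma_t(x)$. This is the transition density of a Brownian bridge. It is Gaussian in $z$, with mean $x+\frac{t'-t}{\sigma-t}(y-x)$ and variance $2(t'-t)(\sigma-t')/(\sigma-t)$ in each coordinate. The mild equation becomes
\begin{equation}\label{eq:Y}
Y_{t'}(z)=\int\Pi_{0,t'}(x,z)Y_0(x)\,dx+\int_0^{t'}\!\!\int\Pi_{t,t'}(x,z)\,\beta\,Y_t(x)\,\xi(dt,dx).
\end{equation}

Here $Y_0(x)=g(x)e^{-p\cdot x-|x|^2/4\sigma}$. By (\ref{eq:g}), $|Y_0|\le3$ everywhere and $Y_0\ge1/3$ on $B(0,\Lambda^{-3/4})$. Thus $\int\phi Y_0\ge1/3-o(1)$ for the bump $\phi$ at the origin. For $|x|\le R$, the average of $\phi$ under $\Pi_{0,t}(x,\cdot)$ differs from $\phi(x)$ by at most $C\Lambda^{d+1}(\Lambda t+\sqrt t)$. Therefore
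\begin{equation}\label{eq:start}
E\int\phi\,Y_t\,dx\ge\tfrac14\qquad\text{for }0<t\le\Lambda^{-2d-4}.
\end{equation}

\subsection{White noise with random coefficients}

Assume (W), and put $e_t=|Y_t|_2^2$. Then $d\langle M\rangle_t=a_te_t\,dt$ with $\kappa^{-2}\le a_t\le\kappa^2$. We compare $M^2$ with a forecast of its remaining quadratic variation.

Regard $Y$ as a square integrable random element of $L^2((0,\sigma)\times\R)$, and let $\mathcal Y_t=E[Y\mid\cF_t]$. By (\ref{eq:Y}),
\[
d\mathcal Y_t=\int\pi_{t,x}\,\beta\,Y_t(x)\,\xi(dt,dx),\qquad\pi_{t,x}(t',z)=1_{t'>t}\,\Pi_{t,t'}(x,z),
\]
and
\[
|\pi_{t,x}|_2^2=\int_t^\sigma\Big(\frac{\sigma-t}{8\pi(t'-t)(\sigma-t')}\Big)^{1/2}dt'\le\sqrt\sigma.
\]
Define
\[
Z_t=|\mathcal Y_t|_2^2-\int_0^te_r\,dr=\int_t^\sigma\!\!\int\mathcal Y_t(t',z)^2\,dz\,dt'.
\]
This process is continuous and nonnegative, with $Z_\sigma=0$. By (\ref{eq:start}) and Cauchy-Schwarz, $Z_0\ge s^{-C}$; here we use that (\ref{eq:start}) holds equally for the conditional expectation given $\cF_0$. Since $\langle\mathcal Y_t,\pi_{t,x}\rangle^2\le\sqrt\sigma Z_t$, It\^o's formula shows that $Z$ has drift $(-1+O(\sqrt\sigma))e_t$ and that $d\langle Z\rangle_t\le C\sqrt\sigma Z_te_t\,dt$.

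We now use a self-similar supersolution, as is done for controlled martingales in \cite{AZ}. Set
\[
\eta=\frac1{12\kappa^4},\qquad\hat Z=Z+e^{-n/2},\qquad v=\frac{M^2}{3\kappa^2\hat Z},\qquad\Phi=\frac{\hat Z^{-\eta}}{1+v}.
\]
As a function of $(M,\hat Z)$, $\Phi$ satisfies $|\partial_{\hat Z}^i\partial_M^j\Phi|\le C\Phi\hat Z^{-i-j/2}$ for $i+j\le2$. Its drift is therefore
\[
\frac{\Phi\,e_t}{\hat Z}\Big[\eta-\frac v{1+v}+\frac{a_t}{3\kappa^2}\,\frac{3v-1}{(1+v)^2}+O(\sigma^{1/4})\Big].
\]
We have $4\eta\le a_t/(3\kappa^2)\le1/3$. So the two middle terms sum to at most
\[
-\frac{v^2+4\eta}{(1+v)^2}\le-2\eta.
\]
Thus $\Phi$ is a bounded supermartingale for large $s$. Initially $\Phi\le s^C$, while $\Phi_\sigma\ge\frac12e^{\eta n/2}$ on the event $\{|M_\sigma|\le e^{-n/4}\}$. This event therefore has probability at most $2s^Ce^{-\eta n/2}$, which proves Proposition \ref{pr:step} in case (W).

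\subsection{The remaining cases}

Now $c=0$ and $\beta=1$. Conditioning on $\cF_0$, we may take $g$ deterministic.

\emph{Step 1: the second moment.} We have $|g|\le3e^{s^{1/3}}$, and $g$ is supported in the unit ball. Iterating Proposition \ref{pr:mom} with unit vectors $\lambda$ gives
\[
\|V^*(t,x)\|_2\le Ce^{s^{1/3}+\nu t-|x|},
\]
with $\nu$ depending only on the data. Define
\[
[f]^2=\int_0^\infty e^{-2\nu t}\,E\big|\langle V^*(t),f(t,\cdot)\rangle\big|^2dt,
\]
so that $[f]\le Ce^{s^{1/3}}|f|_2$. For $r\le t$, It\^o's isometry reads
\[
E\langle V^*(t),\varphi\rangle^2=E\langle V^*(t-r),P_r\varphi\rangle^2+\int_0^rE\,\cQ\big(V^*(t-r')P_{r'}\varphi\big)\,dr'.
\]
Apply this to the real and imaginary parts of $f(t,\cdot)$, and integrate against $e^{-2\nu t}dt$. Keeping only the first term on the right gives the second inequality in (\ref{eq:adm}). Keeping only the second term, with $r=t$, gives the third. Hence $[\,\cdot\,]/(Ce^{s^{1/3}})$ is admissible.

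Choose a cutoff $0\le\chi_0\le1$ supported in $(-\frac12,\frac12)$ and equal to one near zero, with $|\chi_0^{(j)}|\le C^{j+1}j!^2$. Let $f(t,x)=\chi_0(t/\sigma)\Gamma_t(x)$. The martingale property and (\ref{eq:start}) give
\[
[f]\le\|M_\sigma\|_2\le\|X\|_2,\qquad[\phi f]\ge s^{-C}.
\]
Also,
\[
|\hat f(\tau,k)|\le Ce^n\Big|\int\chi_0(t/\sigma)\,e^{-(\sigma-t)|k|^2-i\tau t}dt\Big|.
\]
Integrating by parts $j$ times and optimizing in $j$ bounds this by
\[
Ce^n\exp\Big(-\sqrt{\sigma(|k|^2+|\tau|)}\,/C\Big).
\]
Since $\sqrt\sigma\Lambda=s^{9/8}$, the part of $f$ with spectrum outside $\Sigma(\Lambda)$ has $L^2$ norm at most $e^{-s}$. Moreover $|f|_2\le s^Ce^n$. Applying Proposition \ref{pr:bump} to the remaining part, we get
\[
s^{-C}\le[\phi f]\le\exp(Cs^{1/10})\,\|X\|_2+e^{-s/2}.
\]
With $u=s^{1/9}$, it follows that $\|X\|_2\ge e^{-u}$ for large $s$.

Proposition \ref{pr:mom} with $H=3e^{p\cdot x+|p|^2t}$ gives $\|X\|_4\le6$. By the Paley-Zygmund inequality, the event $\mathcal A=\{|X|\ge e^{-u}/2\}$ has probability at least $e^{-5u}$.

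\emph{Step 2: from small probability to high probability.} We rotate the noise, a device used for Gaussian polynomials in \cite{Kane}. Let $\xi'$ be an independent copy of $\xi$. Define $X(\theta)$ as $X$, with $\xi$ replaced by $\xi\cos\theta+\xi'\sin\theta$.

For large $s$, the proof of Proposition \ref{pr:mom} applies uniformly to complex $|\theta|\le12$. The terms of the series defining $X(\theta)$ are trigonometric polynomials in $\theta$, and their norms decay geometrically. By Cauchy's formula, $X(\theta)$ has a holomorphic version with $E\sup_{|\theta|\le11}|X(\theta)|\le C$.

We use two classical facts.
\begin{itemize}
\item \emph{Cartan's estimate} \cite[Chapter I]{Levin}. Let $F$ be holomorphic with $|F|\le A|F(0)|$ on $|\theta|\le11$, and let $0<\epsilon<1/2$. Then $|F|\ge|F(0)|A^{-C\ln(1/\epsilon)}$ on $[0,2]$, outside a set of measure $\epsilon$.
\item \emph{Reverse hypercontractivity} \cite{Borell,MORSS}. Let two copies of a Gaussian noise have correlation $\varrho\in[0,1/2]$. If $\mathcal A$ is determined by the first and $\mathcal B$ by the second, then $P(\mathcal A\cap\mathcal B)\ge(P(\mathcal A)P(\mathcal B))^2$.
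\end{itemize}
Let $\mathcal B_\theta=\{|X(\theta)|\le e^{-n/4}\}$. For real $\theta$ its probability is $P(\mathcal B_0)$. On the event $\mathcal A\cap\{\sup_{|\theta|\le11}|X(\theta)|\le e^{20u}\}$, Cartan's estimate gives $|X(\theta)|\ge e^{-Cu^2}$ on $[0,2]$, outside a set of measure $e^{-20u}$. Since $u^2=o(n)$, we obtain
\[
\frac\pi6\big(e^{-5u}P(\mathcal B_0)\big)^2\le\int_{\pi/3}^{\pi/2}P(\mathcal A\cap\mathcal B_\theta)\,d\theta\le Ce^{-20u}.
\]
Thus $P(\mathcal B_0)\le Ce^{-5u}$. This completes the proof of Proposition \ref{pr:step}.\qed

\section{The Harnack Inequality for Solutions of Arbitrary Sign}\label{sec:harnack}

\subsection{Exclusion of points of rapid decay}

Let $V$ be a solution on $I\times D$ with $I$ open, and keep the scales (\ref{eq:scales}). For a given sample path, call $(t_0,x_0)$ \emph{$s$-critical} if the following hold. First, $|t_0|,|x_0|\le s$ and $V(t_0,x_0)\ne0$. Second, the cylinder $\{|t-t_0|\le2\sigma,\ |x-x_0|\le2R\}$ lies in $I\times D$, and on it
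\begin{equation}\label{eq:crit}
|V(t,x)|\le2\,|V(t_0,x_0)|\,e^{p\cdot(x-x_0)-q(t-t_0)}
\end{equation}
for some $p,q$ with
\begin{equation}\label{eq:pq}
|p|\le s,\qquad|q|\le2s^2,\qquad|p|^2+q\ge s^2/2.
\end{equation}

\begin{proposition}\label{pr:crit}
There is a random integer $S\ge1$, with $\|S\|_m\le C_m$ for all $m$, such that almost surely no $s$-critical point exists for any integer $s\ge S$.
\end{proposition}

\begin{proof}
Fix a large $s$. Consider the triples $(t_0,x_0,p)$ with coordinates in $s^{-8}\mathbb Z$ and $|t_0|,|x_0|,|p|\le s$, for which $[t_0-\sigma,t_0+\sigma]\times\bar B(x_0,R)$ lies in $I\times D$. There are at most $s^C$ of them.

Fix one triple, and take $\chi$ as in Proposition \ref{pr:loc}. Let $\Omega_0\in\cF_{t_0}$ be the event that $V(t_0,x_0)\ne0$ and that $V(t_0,\cdot)/V(t_0,x_0)$ satisfies the inequalities (\ref{eq:g}) within $\bar B(x_0,R)$. Then $\tilde V=1_{\Omega_0}V/V(t_0,x_0)$ is a solution for $t\ge t_0$. Let $V^*$ be the free solution from $\chi\tilde V(t_0)$. Put $z=(t_0+\sigma,x_0-2\sigma p)$ and $L=\exp(2s^{1/3})$. We declare three events bad:
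\begin{enumerate}
\item $\Xi>s^{\alpha/16}$, where $\Xi$ comes from Proposition \ref{pr:holder} with $\rho=1/s$;
\item $\Omega_0$ occurs and $|V^*(z)|\le e^{-\sigma|p|^2-n/4}$;
\item $|\tilde V|\le L$ on $[t_0,t_0+\sigma]\times\bar B(x_0,R)$, but $|\tilde V(z)-V^*(z)|>e^{-2n}$.
\end{enumerate}
Each has probability at most $C_ms^{-m}$ for every $m$. For the first this is Markov's inequality. For the second it is Proposition \ref{pr:step} under $P(\cdot\mid\Omega_0)$. For the third it is Proposition \ref{pr:loc}, because $R^2/\sigma=s^{5/12}$ dominates both $\ln L$ and $n$.

The union of the bad events over all triples obeys a bound of the same form. It therefore suffices to show that no $s$-critical point exists outside this union.

Suppose that $(t',x')$ is one, with parameters $p',q$. Round the coordinates of $(t',x',p')$ towards zero to get a triple $(t_0,x_0,p)$ of the grid. On the cylinder of Proposition \ref{pr:holder}, (\ref{eq:crit}) gives $|V|\le C|V(t',x')|$. Since the first bad event does not occur,
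\[
V(t_0,x)=\big(1+O(s^{-\alpha/16})\big)V(t',x')\qquad\text{for }|x-x_0|\le s^{-3/2}.
\]
Rounding changes the exponent in (\ref{eq:crit}) by $o(1)$. So $\Omega_0$ occurs, and
\[
|\tilde V(t,x)|\le3e^{p\cdot(x-x_0)-q(t-t_0)}\le L\qquad\text{on }[t_0,t_0+\sigma]\times\bar B(x_0,R).
\]
By (\ref{eq:pq}), this gives $|\tilde V(z)|\le4e^{-\sigma|p|^2-n/2}$. The absence of the other two bad events gives $|\tilde V(z)|\ge e^{-\sigma|p|^2-n/4}-e^{-2n}$. Since $\sigma|p|^2\le n$, these bounds are incompatible for large $s$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:harnack}
Let Assumption \ref{as} hold. Let $I$ be an open interval, $D\subset\R^d$ a connected open set, and $V$ any solution of (\ref{eq:main}) on $I\times D$.

(i) There is a random variable $\Theta\ge1$, all of whose moments are bounded in terms of the data alone, such that almost surely
\[
\sup_{Q^-}|V|\le e^{C\Theta}\,\sup_{Q^+}|V|
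\]
for every compact $Q^-\subset I\times D$ and every nonempty open $Q^+\subset I\times D$ lying strictly later than $Q^-$. Here $C$ depends only on $Q^-,Q^+,I$ and $D$.

(ii) If $D=\R^d$ and $I'\subset I$ is compact, there is a deterministic $C=C(I,I',d)$ such that almost surely
\[
\sup_{t\in I',\,x\in\R^d}e^{-C|x|^2}|V(t,x)|<\infty.
\]
\end{theorem}

\begin{remark}
Some spatial richness of the noise is necessary. If $\xi=dW$, then $e^{-W(t)+t/2}V$ solves the deterministic heat equation and both assertions fail. The null controllability result of \cite{LW} rules out (i) for the analytic coefficients treated there. We make no claim that the exponent $1/20$ in (N) is optimal.

Adaptedness is also necessary. In case (S) the field $e^{-b_*W}V$ solves a parabolic equation path by path. By \cite{FI}, that equation can be driven to zero by a controller who knows the whole path of $W$.
\end{remark}

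\begin{proof}[Proof of Theorem \ref{thm:harnack}]
Let $\gamma:[a,a']\to D$ be a $C^2$ curve and let $\rho\le1$. Suppose that the tube
\[
\mathcal U=\{(t,x):a<t\le a',\ |x-\gamma(t)|<\rho\}
\]
has closure in $I\times D$. Its \emph{cap} is $\mathcal U^+=\mathcal U\cap\{t\ge a'-\rho\}$. Put
\[
\upsilon=1+|a|+|a'|+\|\gamma\|_{C^2},\qquad\lambda=C_\rho+S^2+16\upsilon^2,
\]
where $C_\rho$ is a large constant depending on $\rho$ and $d$. Define
\[
\psi(x)=(\rho^2-|x|^2)^{-3},\qquad\Psi(t,x)=\psi(x-\gamma(t))+\frac1{t-a}-\lambda t.
\]
We claim that on $\mathcal U$
\begin{equation}\label{eq:tube}
|V(t,x)|\le\exp\Big(\psi(x-\gamma(t))+\frac1{t-a}+\lambda(a'-t)\Big)\sup_{\mathcal U^+}|V|.
\end{equation}

We may assume that $V$ is not identically zero on $\mathcal U$. Since $\Psi$ blows up at the bottom and on the side of the tube, $|V|e^{-\Psi}$ attains a positive maximum at some $(t_0,x_0)\in\mathcal U$. If this point is in the cap, (\ref{eq:tube}) follows.

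Suppose that it is not. Let $p=\nabla\Psi(t_0,x_0)$ and
\begin{gather*}
q=-\partial_t\Psi(t_0,x_0)=\lambda+(t_0-a)^{-2}+p\cdot\gamma'(t_0),\\
s=\Big\lceil\big(|p|^2+\lambda+(t_0-a)^{-2}\big)^{1/2}\Big\rceil.
\end{gather*}
Then $s$ is large, $s\ge S$ and $s\ge4\upsilon$. Hence $|t_0|,|x_0|\le s$ and $|p\cdot\gamma'|\le s^2/4$, so (\ref{eq:pq}) holds.

In this paragraph constants may depend on $\rho$. We have $t_0-a\ge1/s$, and $|p|\le s$ forces
\[
\rho^2-|x_0-\gamma(t_0)|^2\ge s^{-1/4}/C.
\]
On the cylinder $\{|t-t_0|\le2\sigma,\ |x-x_0|\le2R\}$, the point $x-\gamma(t)$ stays within $3R$ of $x_0-\gamma(t_0)$. So this cylinder lies in $\mathcal U$, and $|D^2\psi|\le Cs^{5/4}$ at the points concerned. On the cylinder, $\Psi$ therefore differs from its tangent affine function by at most
\[
C\big(s^{5/4}R^2+s\upsilon\sigma^2+s^3\sigma^2\big)\le Cs^{-1/12}<\ln2.
\]
Maximality now gives (\ref{eq:crit}). Thus $(t_0,x_0)$ is $s$-critical, contrary to Proposition \ref{pr:crit}. This proves (\ref{eq:tube}).

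Since $D$ is connected, every point of $Q^-$ is interior to a tube whose cap lies in $Q^+$. A finite covering gives (i) with $\Theta=S^2$.

For (ii), fix $a,a'\in I$ and $\rho$ with $I'\subset(a,a'-\rho)$. Take $\gamma(t)=\omega(t)x$, where $\omega$ is smooth, equal to one on $I'$ and zero on $[a'-\rho,a']$. The cap does not depend on $x$, and $\upsilon\le C(1+|x|)$. So (ii) follows from (\ref{eq:tube}).
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Uniqueness without growth conditions}

\begin{theorem}\label{thm:unique}
Under Assumption \ref{as}, two solutions of (\ref{eq:main}) on $[0,T)\times\R^d$ with the same initial value are indistinguishable.
\end{theorem}

\begin{proof}
Let $V$ be their difference, extended by zero to negative times. This is a solution on $(-\infty,T)\times\R^d$. Fix $T'<T$. By Theorem \ref{thm:harnack}(ii) there is a deterministic $C_1$ such that the events
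\[
\Omega_R=\big\{|V|\le e^{C_1R^2}\text{ on }[0,T']\times\bar B(0,R)\big\}
\]
have probability tending to one as $R\to\infty$.

Let $\sigma_0=\min\{\tau_2,\ 1/(256d(C_1+1))\}$. Apply Proposition \ref{pr:loc}, in which now $V^*=0$. For any $\sigma\le\min(\sigma_0,T')$ and any $y$, it gives $\|1_{\Omega_R}V(\sigma,y)\|_2\le Ce^{-R^2}$ for large $R$. Hence $V(\sigma,y)=0$ almost surely. Repeating the argument in steps of length $\sigma_0$ covers $[0,T']$.
\end{proof}

\begin{example}\label{ex:nonlinear}
Consider the nonlinear equation
\[
du=\big(u_{xx}+F(u)\big)\,dt+\varsigma(u)\,\xi(dt,x),
\]
with space-time white noise. Suppose that $F$ is Lipschitz and that
\[
\kappa^{-1}|u-u'|\le|\varsigma(u)-\varsigma(u')|\le\kappa|u-u'|.
\]
The difference of two solutions solves (\ref{eq:main}) in case (W), with $c$ and $\beta$ given by difference quotients. Thus a continuous adapted solution on the line is determined by its initial value, however fast it might grow in $x$. For constant $\varsigma$ and $F=0$ this is false, since Tychonoff's solution can be added.
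\end{example}

\subsection{Local backward uniqueness and control of the heat equation}

\begin{theorem}\label{thm:back}
Let Assumption \ref{as} hold, let $D$ be connected, and let $V$ be a solution on $[0,T]\times D$. For every compact $Q^-\subset(0,T)\times D$ and every ball $B$ with $\bar B\subset D$,
\[
\sup_{Q^-}|V|\le e^{\Theta'}\sup_B|V(T,\cdot)|\qquad\text{a.s.},
\]
where $\Theta'\ge0$ has all moments bounded independently of $V$. In particular, almost surely, if $V(T,\cdot)$ vanishes on some nonempty open set, then $V$ vanishes on $[0,T]\times D$.
\end{theorem}

\begin{proof}
Let $\chi$ be a cutoff for $B$ equal to one on a smaller ball $B'$. Continue $V$ on $B'$ beyond time $T$ by the free solution from $\chi V(T)$. The result is a solution on $(0,T+2)\times B'$. Its supremum over $(T+1,T+2)\times B'$ is at most $\sup_B|V(T,\cdot)|$ times a variable with bounded moments.

Theorem \ref{thm:harnack} for the continued solution now bounds $|V|$ on $[T-\epsilon,T]\times\bar B''$, where $\bar B''\subset B'$. Choose $\epsilon$ so small that this set is later than $Q^-$. A second application, to $V$ on $(0,T)\times D$, gives the inequality. For the last assertion, use countably many $B$ and $Q^-$, together with continuity.
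\end{proof}

Consider any control system whose state solves (\ref{eq:main}) on $[0,T]\times D$. The controls may act outside $D$ in the drift, in the diffusion or through a boundary, and they need only be adapted. If the initial state is not identically zero on $D$, then the final state almost surely vanishes on no open subset of $D$. Case (S) gives this conclusion in every dimension, for a dense set of smooth time-independent periodic coefficients. It also applies to differences of solutions in Example \ref{ex:nonlinear}.

\subsection{Controllability of the stochastic Burgers equation}

Let $J$ be an open interval. A \emph{Cole-Hopf solution} of (\ref{eq:burgers}) on $[0,T]\times J$ is a field $U=-\partial_x\ln V$, where $V$ is a positive solution of (\ref{eq:she}) there. For space-time white noise this is the local form of the definition in \cite{BG}.

For smooth stationary noise it includes every adapted classical solution. Indeed, write $\xi(dt,x)=d\mathcal W(t,x)$, with pointwise variance rate $\varrho_0$, and fix $x_*\in J$. It\^o's formula shows that
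\[
\ln V(t,x)=-\int_{x_*}^xU(t,x')\,dx'+\int_0^t(U^2-U_x)(r,x_*)\,dr+\mathcal W(t,x_*)-\frac{\varrho_0t}2
\]
defines a solution of (\ref{eq:she}). The definition imposes nothing outside $J$, so it allows arbitrary adapted forces and boundary controls there.

Say that $\xi$ has \emph{range} $\ell\ge0$ if test functions with supports more than $\ell$ apart give independent Brownian motions. White noise satisfies (N) and has range zero. Smooth stationary noises satisfying (N) exist with any positive range. One example has spectral density $\sum_{j\ge0}2^{-j^2}|\hat\varphi(2^{-j}k)|^2$, where $\varphi$ is a smooth probability density with sufficiently small support.

\begin{theorem}\label{thm:burgers}
Let $\xi$ be a noise on the line that satisfies (N) and has range $\ell$. Let $U,\bar U$ be Cole-Hopf solutions of (\ref{eq:burgers}) on $[0,T]\times J$. Almost surely, if $U(T,\cdot)=\bar U(T,\cdot)$ on some subinterval of length greater than $2\ell$, then $U=\bar U$ on $[0,T]\times J$.
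\end{theorem}

\begin{proof}
Equality of $U(T)$ and $\bar U(T)$ says only that $V(T)$ and $\bar V(T)$ are proportional. The factor is not known before time $T$, so we cannot work with a difference. Instead we use the determinant
\[
\mathcal D(t,x_1,x_2)=V(t,x_1)\bar V(t,x_2)-\bar V(t,x_1)V(t,x_2),
\]
familiar from the multi-layer stochastic heat equation \cite{OW}.

Fix a rational $z$ with $[z,z+\ell]\subset J$. Let $J_1,J_2$ be the two components of $J\setminus[z,z+\ell]$. The restrictions of $\xi$ to $J_1$ and $J_2$ are independent. So It\^o's product rule, applied to product test functions, has no covariation term. By density it gives
\[
d\mathcal D=\Delta\mathcal D\,dt+\mathcal D\,\big(\xi(dt,x_1)+\xi(dt,x_2)\big)\qquad\text{on }[0,T]\times J_1\times J_2.
\]
Each restriction is a cylindrical Brownian motion on a closed subspace of the Hilbert space defined by $\cQ$. Adjoin independent cylindrical Brownian motions on the two orthogonal complements. This extends the restrictions to independent copies $\xi_1,\xi_2$ of $\xi$. Hence $\mathcal D$ is a solution in case (P), and Theorem \ref{thm:back} applies to it, simultaneously for all rational $z$.

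Suppose now that $U(T)=\bar U(T)$ on an open interval $J'$ longer than $2\ell$. If $[z,z+\ell]\subset J'$, then $\mathcal D(T)$ vanishes on an open subset of $J_1\times J_2$. Hence $\mathcal D=0$ on $[0,T]\times J_1\times J_2$. This means that $V(t,\cdot)/\bar V(t,\cdot)$ is constant on $J\setminus[z,z+\ell]$ for every $t$.

The interval $J'$ contains two disjoint intervals of the form $[z,z+\ell]$. Their complements overlap and cover $J$. So the ratio is constant on $J$, and $U=\bar U$.
\end{proof}

In particular, suppose that the initial state differs on $J$ from that of a target trajectory, however slightly, and that $J$ is longer than $2\ell$. Then every adapted control acting outside $J$ misses that trajectory at time $T$ with probability one. For space-time white noise the uncontrolled interval $J$ may be arbitrarily short.

\end{document}
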